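\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cQ{\mathcal{Q}}
\def\cJ{\mathcal{J}}
\def\one{\mathbf{1}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}

\begin{document}

\title[Gaussian concentration for zeroes and nodal domains]{Gaussian Concentration and Moderate Deviations for Zeroes and Nodal Domains of Stationary Gaussian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a stationary Gaussian process whose spectral density is dominated by a decaying exponential, we prove that the number of zeroes in $[0,T]$ obeys Bernstein's inequality, and satisfies the moderate deviation principle at every scale between $\sqrt T$ and $T$. The covariance need not be integrable, and the sinc process is included. The same results hold for the nodal volume in every dimension. For the number of nodal domains we obtain a Gaussian lower tail at all scales and a Gaussian upper tail on a polynomial range. These have the exact constant when the spectral density is bounded below near the origin.
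\end{abstract}

\section{Introduction}

The number of zeroes of a stationary Gaussian process in $[0,T]$ has a mean given by the Kac--Rice formula and, under mild conditions, Gaussian fluctuations of order $\sqrt T$ \cite{Cuz,Slud}. At the other extreme, Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} proved that for a class of analytic processes with integrable covariance, a deviation of size $\eta T$ has probability at most $Ce^{-c(\eta)T}$. Their rate $c(\eta)$ is not explicit, and they asked whether such a bound holds for the covariance $\sin(t)/t$. A general conjecture for bounded spectral densities was made in \cite{FFP}. Between the two scales, the moment asymptotics of Ancona--Letendre \cite{AL} and Gass \cite{Gass} give tails of any polynomial order. One would like to know whether the Gaussian tail seen at scale $\sqrt T$ persists all the way to scale $T$. For smooth statistics of random \emph{complex} zeroes, moderate deviations were obtained by Tsirelson \cite{Tsi}.

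In higher dimensions the zero count has two successors, the nodal volume and the number of nodal domains. The latter is not a local functional. Its law of large numbers is due to Nazarov and Sodin \cite{NS2}, and its central limit theorem to Beliaev, McAuley and Muirhead \cite{BMM1} and, for integrable covariances, to McAuley \cite{McA}. The available tail bounds are far from Gaussian. The estimates of \cite{RV,BMR} concern lower deviations of volume order, and their speed is below the volume. In a planar square of side $R$, the $2m$-th central moment is bounded in \cite{McA} by $R^{14m/5+\vep}$, where Gaussian tails would give $R^{2m}$. The sharper bounds of that paper require fast decay of arm events, which excludes the planar nodal level. For spherical harmonics \cite{NS1} and trigonometric polynomials \cite{NZ}, isoperimetry gives exponential concentration, with a rate that is a high power of the relative deviation.

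In this paper we prove Gaussian tail bounds for all three quantities by one method, which uses neither summable correlations nor quantitative percolation estimates.

\medskip
Throughout, $f$ is a centered stationary Gaussian field on $\R^d$, of variance one and spectral density $p$:
\[
r(x):=\E[f(0)f(x)]=\int_{\R^d}e^{i\lm\cdot x}p(\lm)\,d\lm .
\]
We use three conditions, none of which asks for continuity of $p$. The second implies the first.

\smallskip\noindent
\textbf{Assumption S:} $\sup_\lm(1+|\lm|)^mp(\lm)<\infty$ for every $m$.

\noindent
\textbf{Assumption A:} $\sup_\lm e^{\kappa|\lm|}p(\lm)<\infty$ for some $\kappa>0$.

\noindent
\textbf{Assumption P:} $p$ is bounded away from zero in a neighborhood of the origin.

\smallskip
Let $\Lambda_R=[0,R]^d$ and $n=R^d$, with $R\ge1$. Constants $c,C\in(0,\infty)$ depend only on $p$, unless we say otherwise. For random variables $\Phi_R$ and numbers $x_R\to\infty$, the upper and lower moderate deviation asymptotics are
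\begin{equation}\tag{MD$_\pm$}
\log\P\Big(\pm(\Phi_R-\E\Phi_R)\ge x_R\sqrt{\var\Phi_R}\Big)=-\big(\tfrac12+o(1)\big)x_R^2 .
\end{equation}

\begin{theorem}\label{t:zero}
Let $d=1$, and let $N_T$ be the number of zeroes of $f$ in $[0,T]$. Under Assumption A,
\begin{equation}\label{e:bern}
\P\big(|N_T-\E N_T|\ge t\big)\le2\exp\Big(-c\min\Big\{\frac{t^2}{T},\,t\Big\}\Big),\qquad\forall t>0,\ T\ge1 .
\end{equation}
Further, $\var N_T\asymp T$ as $T\to\infty$, and $N_T$ satisfies both \textup{(MD$_+$)} and \textup{(MD$_-$)} whenever $x_T=o(\sqrt T)$.
\end{theorem}

\begin{remark}
Assumption A holds for all processes covered by \cite[Theorem 1.1]{BDFZ}, and for every bounded density of compact support. Thus \eqref{e:bern} answers the question about $\sin(t)/t$ and contains the compactly supported case of \cite[Conjecture 1]{FFP}. It gives the rate $c(\eta)\ge c\eta^2$ for $\eta\le1$, and by \textup{(MD$_\pm$)} this order is optimal.
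\end{remark}

Theorem \ref{t:zero} is the case $d=1$ of the next result. Let $V_R$ be the $(d-1)$-dimensional Hausdorff measure of $\{f=0\}\cap\Lambda_R$.

\begin{theorem}\label{t:vol}
\textup{(a)} Under Assumption S, $\var V_R\asymp n$ as $R\to\infty$, and $\P(V_R\le\E V_R-t)\le e^{-ct^2/n}$ for all $t>0$. Further, $V_R$ satisfies \textup{(MD$_-$)} whenever $x_R=o(\sqrt n)$.

\noindent\textup{(b)} Under Assumption A, also $\P(V_R\ge\E V_R+t)\le e^{-c\min\{t^2/n,\,t\}}$ for all $t>0$, and $V_R$ satisfies \textup{(MD$_+$)} whenever $x_R=o(\sqrt n)$.
\end{theorem}

Let $F_R$ be the number of nodal domains in $\Lambda_R$, that is, of connected components of $\{f\ne0\}\cap\Lambda_R$. Domains that meet $\partial\Lambda_R$ are counted.

\begin{theorem}\label{t:dom}
Let $d\ge2$.

\noindent\textup{(a)} Under Assumption S, $\var F_R\le Cn$ and
\[
\P(F_R\le\E F_R-t)\le e^{-ct^2/n},\qquad\forall t>0 .
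\]
\textup{(b)} Under Assumption A,
\[
\P(F_R\ge\E F_R+t)\le C\exp\Big(-c\min\Big\{\frac{t^2}n,\,t^{1/d}\Big\}\Big),\qquad\forall t>0 .
\]
\textup{(c)} Under Assumptions S and P, $\var F_R\asymp n$ as $R\to\infty$, and $F_R$ satisfies \textup{(MD$_-$)} whenever $x_R=o(\sqrt n)$. Under Assumptions A and P, it also satisfies \textup{(MD$_+$)} whenever $x_R=o(n^{1/(4d-2)})$.
\end{theorem}

\begin{remark}
All parts apply to the Bargmann--Fock field $r(x)=e^{-|x|^2/2}$, and to the band-limited field with $p$ uniform on a ball, whose covariance is not integrable. Parts \textup{(a)} and \textup{(b)} give $\E|F_R-\E F_R|^m\le C_mn^{m/2}$ for every $m$. The upper tail of $F_R$ is the one case where we do not reach the full range. Our bound is Gaussian for $t\le n^{d/(2d-1)}$, and we do not claim that the exponent $1/d$ is optimal.
\end{remark}

The isoperimetric method of \cite{NS1} does not seem able to reach the rate $\eta^2$. Heuristically, a proportion $\eta$ of the unit cells lies within distance $\eta$ of a change of topology, and a perturbation that knows which cells these are can change all of them at a cost of only $\eta^3n$. We instead reveal the field gradually along a Brownian path, as in the proof of Gaussian concentration in \cite{CIS}. When noise of variance $s$ remains, the conditional mean of the count is smooth. Its gradient is a pivotal measure in the sense of \cite{BMR,BMM2}, of size about $s^{-1/2}$, which lives on the few unstable cells. Boundedness of $p$ controls the bracket of the resulting martingale by the sum of the squares of these local contributions.

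The main work is to obtain exponential moments of this bracket, and to control the final stretch of time, in which the count jumps. Both come from Proposition \ref{p:dec}, which says that the instabilities of different cells have joint moments like those of independent variables. We also borrow the division into stable and unstable cells from \cite{NS1}, the counting of components by polynomial approximation from Yomdin \cite{Yom}, and Severo's use of Cameron--Martin shifts in the Burton--Keane argument \cite{Sev}.

\medskip
Section \ref{s:red} derives the theorems from Propositions \ref{p:key} and \ref{p:br}. Section \ref{s:cells} studies unstable cells, and Section \ref{s:piv} the pivotal measure. The two propositions are then proved in Sections \ref{s:mom} and \ref{s:br}.

\section{Proofs of Theorems \ref{t:vol} and \ref{t:dom}}\label{s:red}

\subsection{A martingale and two propositions}
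Assumption S is in force from now on. Let $q$ have Fourier transform $(2\pi)^{d/2}\sqrt p$. Let $(W_t)_{t\le1}$ be a cylindrical Brownian motion on $L^2(\R^d)$ with filtration $\cF_t$, and set $B_t=q*W_t$. Then $B_t$ is smooth and has the law of $\sqrt t f$, and we take $f=B_1$. The Cameron--Martin space of $f$ consists of the functions $q*v$, $v\in L^2$.

For a square integrable functional $\Phi$ and $s\in(0,1]$, put
\[
u_s(g):=\E\,\Phi(g+\sqrt sf),\qquad M_s:=\E[\Phi(f)\mid\cF_{1-s}]=u_s(B_{1-s}).
\]
Let $Du_s(g)\in L^2$ be defined by $\langle Du_s(g),v\rangle=\partial_{q*v}u_s(g)$. The It\^o--Clark representation reads
\begin{equation}\label{e:clark}
\Phi(f)=\E\Phi+\int_0^1\langle Du_{1-t}(B_t),dW_t\rangle .
\end{equation}
Thus $M_1=\E\Phi$, and $M_s-M_1$ is the terminal value of a continuous martingale with bracket
\[
\cQ_s:=\int_s^1\|Du_\tau(B_{1-\tau})\|^2\,d\tau .
\]

Fix any orthonormal coordinates on $\R^d$; no constant will depend on this choice. The \emph{cells} are $Q_j=j+[0,1]^d$, $j\in\Z^d$. A \emph{box} is a product of $d$ compact intervals, some of which may be points. A set $D$ is \emph{admissible} if it is a finite union of boxes and no cell meets two of them. We write $F_D(\ph)$ for the number of components of $\{\ph\neq0\}\cap D$.

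\begin{proposition}\label{p:key}
There are $\nu,\theta_0\in(0,1)$ with the following property. Let $D$ be admissible and meet at most $n$ cells. Let $\Phi=F_D$ and $s\in(0,1]$. Then $\E\Phi\le Cn$, $\E(\Phi-M_s)^2\le Cns^\nu$, and
\begin{equation}\label{e:low}
\E\,e^{-\theta(\Phi-M_s)}\le e^{C\theta^2ns^\nu},\qquad0<\theta\le\theta_0s^\nu .
\end{equation}
Suppose in addition that Assumption A holds and that the boxes of $D$ have dimension at most $k$, where $k\ge1$. Then there are events $\Omega_\ell$, increasing in $\ell\ge1$, with $\P(\Omega_\ell^c)\le Cne^{-\nu\ell}$ and
\begin{equation}\label{e:up}
\E\big[e^{\theta(\Phi-M_s)};\Omega_\ell\big]\le e^{C\theta^2ns^\nu},\qquad0<\theta\le\theta_0\min\{s^\nu,\ell^{1-k}\} .
\end{equation}
\end{proposition}

\begin{proposition}\label{p:br}
Let $\Phi=V_R$, or let $\Phi=F_R$ with $d\ge2$ and Assumption P. Then:

\noindent\textup{(a)} for fixed $s\in(0,1)$ and $\vep>0$ there is $c'>0$ such that $\P(|\cQ_s-\E\cQ_s|>\vep n)\le e^{-c'n}$ for all large $R$;

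\noindent\textup{(b)} $\liminf_{R\to\infty}n^{-1}\var\Phi>0$.
\end{proposition}

\subsection{The tail bounds}
We first transfer Proposition \ref{p:key} to the nodal volume. Choose the coordinates uniformly at random, and choose $z$ uniformly in $[0,2)^{d-1}$. Let $D$ be the intersection of $\Lambda_R$ with the lines $\R\times\{z+2m\}$, $m\in\Z^{d-1}$. This is an admissible union of segments, meeting at most $Cn$ cells. Almost surely, the number of zeroes of $f$ on $D$ is $F_D$ minus the number of segments. By Crofton's formula, $V_R$ is a constant multiple of the average of this number over $D$. For $k=1$ we may let $\ell\to\infty$ in \eqref{e:up}. Jensen's inequality therefore shows that Proposition \ref{p:key} holds for $\Phi=V_R$, after a change of constants, with $k=1$ and with no event $\Omega_\ell$.

Now take $s=1$. The variance upper bounds are immediate. Markov's inequality with $\theta=c\min\{t/n,1\}$ gives the tail bounds of Theorem \ref{t:vol} and of Theorem \ref{t:dom}(a). For the lower tails only $t\le\E\Phi\le Cn$ matters, since $\Phi\ge0$.

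For Theorem \ref{t:dom}(b) we may assume $t\ge\sqrt n$. Take $k=d$, $\ell=t^{1/d}$ and $\theta=c\min\{t/n,\ell^{1-d}\}$. Then \eqref{e:up} bounds the probability by $e^{-\theta t/2}+Ct^2e^{-\nu\ell}$, as required.\qed

\subsection{Moderate deviations}
Let $\Phi$ be as in Proposition \ref{p:br}, so that $v:=\var\Phi\asymp n$. Let $x=x_R\to\infty$ with $x=o(\sqrt n)$, and put $t=x\sqrt v$. Fix $\delta\in(0,\frac12)$, then a much smaller $\vep>0$, and let $s^\nu=\vep$. Call an event \emph{negligible} if for large $R$ its probability is $O(e^{-c\delta^2x^2/\vep})$, with $c$ independent of $\delta$ and $\vep$.

By the Dambis--Dubins--Schwarz theorem, $M_s-\E\Phi=Z(\cQ_s)$ for a standard Brownian motion $Z$ on an enlarged space. We have $|\E\cQ_s-v|=\E(\Phi-M_s)^2\le C\vep n$. Proposition \ref{p:br}(a) and the reflection principle then show that
\begin{equation}\label{e:dds}
\{|M_s-\E\Phi-Z(v)|>\delta t\}\quad\text{is negligible.}
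\end{equation}
Put $\Xi=\Phi-M_s$ and $\theta=c\delta t/(\vep n)$, with $c$ small. Since $\theta\to0$, the bound \eqref{e:low} applies and $\{\Xi<-\delta t\}$ is negligible. Hence, up to a negligible error,
\[
\P(\Phi-\E\Phi\le-t)\le\P\big(Z(v)\le-(1-2\delta)t\big).
\]
Under Assumption A, \eqref{e:up} treats the upper tail in the same way. For $\Phi=F_R$ we take $\ell=x^2/\vep+\nu^{-1}\log n$, which makes $\Omega_\ell^c$ negligible. The constraint $\theta\le\theta_0\ell^{1-d}$ then holds for large $R$, provided $x^{2d-1}=o(\sqrt n)$.

For the matching lower bounds, let $Y=\E[\Xi^-\mid\cF_{1-s}]$. By Jensen's inequality $\E e^{\theta Y}\le1+\E e^{-\theta\Xi}$, so $\{Y>\delta t/4\}$ is negligible. As $\Xi$ is conditionally centered, $\E[|\Xi|\mid\cF_{1-s}]=2Y$. Off this negligible event we thus have $\P(|\Xi|\le\delta t\mid\cF_{1-s})\ge\frac12$. Together with \eqref{e:dds} this gives, up to a negligible error,
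\[
\P\big(\pm(\Phi-\E\Phi)\ge t\big)\ge\tfrac12\P\big(Z(v)\ge(1+2\delta)t\big).
\]
Taking $R\to\infty$, then $\vep\to0$, then $\delta\to0$ proves all the stated cases of (MD$_\pm$).\qed

\section{Unstable cells and their de-correlation}\label{s:cells}

\subsection{Local norms}
Let $K\ge3$ be an integer, to be fixed in \eqref{e:par}. Let $O_j$ be the ball of radius $2\sqrt d$ about $j$, and define Hilbert norms by
\[
\|g\|_j^2:=C_0\sum_{|\alpha|\le K+d}\int_{O_j}|\partial^\alpha g|^2 .
\]
Under Assumption A the fields $B_t$ and the functions $q*v$ are holomorphic in the tube $|\mathrm{Im}\,z|<\kappa/2$. In that case we add the term $C_0\int_{O_j}\int_{|y|<\kappa/4}|g(x+iy)|^2\,dy\,dx$.

Choose $C_0$ so that $\|g\|_j\ge\sum_{|\alpha|\le K}\sup_{Q_j}|\partial^\alpha g|$. Under Assumption A we also arrange that $\|g\|_j$ dominates $|g|$ on a complex neighborhood of $Q_j$ of fixed width. By Plancherel's identity, for some $C_*<\infty$,
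\begin{equation}\label{e:bessel}
\sum_{j\in\Z^d}\|q*v\|_j^2\le C_*\|v\|^2,\qquad\E\|f\|_j^2\le C_* .
\end{equation}
For finite $J$, the restrictions of $f$ indexed by $J$ thus form a Gaussian vector whose covariance has norm at most $C_*$ and trace at most $C_*|J|$. Diagonalizing it gives
\begin{equation}\label{e:norms}
\E\exp\Big(\frac1{4C_*}\sum_{j\in J}\|f\|_j^2\Big)\le e^{|J|/2}.
\end{equation}

\subsection{Two deterministic estimates}
Write $\nabla_G$ for the gradient along a face $G$ of a box. The box itself counts as a face, and $\nabla_G=0$ at a vertex. A \emph{critical zero} of $\ph$ is a point $x$ of an open face $G$ with $\ph(x)=0$ and $\nabla_G\ph(x)=0$.

Fix an admissible $D$. From now on $j$ ranges over the cells that meet $D$. Let $D_j=D\cap Q_j$, which is a box, and let $F_j=F_{D_j}$. With $G$ ranging over the closed faces of $D_j$, set
\[
\sigma_j(\ph):=\min_G\min_{x\in G}\big(|\ph(x)|+|\nabla_G\ph(x)|\big),\qquad X_j(\ph):=\frac{1+\|\ph\|_j}{\min\{\sigma_j(\ph),1\}} .
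\]
Note that $|\sigma_j(\ph)-\sigma_j(\psi)|\le\|\ph-\psi\|_j$.

We use the following form of Thom's isotopy lemma. \emph{Let $\ph_y$, $y\in[0,1]$, be a smooth family with no critical zero on a box, or on any box of a collection of the $D_j$. Then there is an isotopy of their union which preserves each face and carries the sign sets of $\ph_0$ to those of $\ph_y$.} To see this, near a zero $x\in G$ take the vector field $-(\partial_y\ph_y)\,e/(e\cdot\nabla\ph_y)$, where $e=\nabla_G\ph_y(x)$ is frozen. Away from the zeroes take the zero field. A partition of unity yields a field that is tangent to all faces, and along whose flow $|\frac d{dy}\ph_y|$ is locally bounded by a multiple of $|\ph_y|$.

\begin{lemma}\label{l:stab}
Suppose that $\|\ph-g\|_j<\sigma_j(g)$ and $\|\psi-g\|_j<\sigma_j(g)$ for all $j\notin I$. Then
\[
F_D(\ph)-F_D(\psi)\le\sum_{j\in I}F_j(\ph).
\]
\end{lemma}
\begin{proof}
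The segment from $\ph$ to $\psi$ has no critical zero on $D_j$ for $j\notin I$. The resulting isotopy of $\bigcup_{j\notin I}D_j$ preserves the faces shared with $\bigcup_{j\in I}D_j$. So $\ph$ and $\psi$ have equally many nodal domains that avoid the latter set. At most $\sum_{j\in I}F_j(\ph)$ domains of $\ph$ meet it.
\end{proof}

\begin{lemma}\label{l:count}
We have $F_j(\ph)\le CX_j(\ph)^{d/K}$. Under Assumption A, if $\dim D_j\le k$, then also $F_j(\ph)\le C(1+\log X_j(\ph))^k$.
\end{lemma}
\begin{proof}
We may assume $\sigma=\sigma_j(\ph)>0$. On each nodal domain in $D_j$, the function $|\ph|$ attains a maximum at some point $x$. This point is critical along its face, so $|\ph(x)|\ge\sigma$.

Cut $D_j$ into $N$ boxes $U$, on each of which $\ph$ differs by less than $\sigma/2$ from a polynomial $P_U$ of degree at most $m$. The component of $\{P_U^2>\sigma^2/4\}\cap U$ containing $x$ avoids $\{\ph=0\}$, so it lies in the domain of $x$. By the Milnor--Thom bound \cite{Mil}, such a set has at most $C(m+1)^k$ components, where $k\ge\dim D_j$. Hence $F_j\le CN(m+1)^k$.

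Since $\|\ph\|_j/\sigma\le X_j$, Taylor's formula allows $m=K-1$ and $N\le CX_j^{d/K}$. Under Assumption A, Cauchy's estimates allow $N\le C$ and $m\le C(1+\log X_j)$.
\end{proof}

\subsection{Joint moments of the instabilities}

\begin{proposition}\label{p:dec}
There is an integer $L$, not depending on $K$, such that for any indices $J$ at mutual distances at least $L$ and any deterministic $g$,
\begin{equation}\label{e:dec1}
\E\prod_{j\in J}X_j(g+f)^{1/4}\le\prod_{j\in J}C(1+\|g\|_j)^{d/2+1}.
\end{equation}
Consequently, with $b=1/(4L^d)$, every set $J$ satisfies
\begin{equation}\label{e:dec}
\E\prod_{j\in J}X_j(f)^b\le C^{|J|}.
\end{equation}
\end{proposition}

\begin{proof}
The bound \eqref{e:dec} follows from \eqref{e:dec1} by H\"older's inequality over the residue classes modulo $L$. To prove \eqref{e:dec1}, put $\ph=g+f$.

\emph{Step 1: small balls.} For $j\in J$ fix a face $G_j$ of $D_j$, of dimension $k_j$, a point $x_j\in G_j$, and a number $\vep_j\in(0,1]$. Let $\xi_j=(\ph,\nabla_{G_j}\ph)(x_j)$. We claim that for a suitable $L$,
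\begin{equation}\label{e:ball}
\P\big(|\xi_j|\le3\vep_j,\ \forall j\in J\big)\le\prod_{j\in J}C\vep_j^{k_j+3/4}.
\end{equation}

Since $p$ is a density, the covariance of $(f,\nabla f)(0)$ is at least $c_0\mathrm{Id}$ for some $c_0>0$. The same is then true of each $\xi_j$. All derivatives of $r$ lie in $L^2$, so by the Sobolev embedding $\sum_j\sup_{O_j}|\partial^\alpha r|^2<\infty$ for $|\alpha|\le2$, with tails that are uniform in the choice of coordinates. We may therefore choose $L$ so that, for any $l$ of the vectors $\xi_j$, the off-diagonal blocks of their joint covariance $\Sigma$ have squared Hilbert--Schmidt norm at most $c_0^2l/32$. By Weyl's inequality, at most $l/8$ eigenvalues of $\Sigma$ are smaller than $c_0/2$.

Order $J$ by increasing $\vep_j$ and go through the scalar coordinates of the $\xi_j$, block by block. Keep a coordinate if its variance, conditional on those already kept, is at least $c_0/4$. Otherwise discard it. Suppose that $m$ coordinates are discarded in the first $l$ blocks. The covariance $\Sigma$ of these blocks is the sum of two positive semi-definite matrices. One is the covariance of the conditional mean given the kept coordinates, and has a kernel of dimension at least $m$. The other is the conditional covariance, and has trace at most $mc_0/4$. So the $m$ smallest eigenvalues of $\Sigma$ add up to at most $mc_0/4$. This gives
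\[
\frac{c_0}2\Big(m-\frac l8\Big)\le\frac{mc_0}4,\qquad\text{that is,}\qquad m\le\frac l4 .
\]
Let $m_j$ be the number of coordinates discarded in block $j$. Successive conditioning on the kept coordinates bounds the left side of \eqref{e:ball} by $\prod_jC\vep_j^{k_j+1-m_j}$, whatever the means are. The numbers $\log(1/\vep_j)$ are non-negative and non-increasing. Summation by parts thus gives $\sum m_j\log(1/\vep_j)\le\frac14\sum\log(1/\vep_j)$, which proves \eqref{e:ball}.

\emph{Step 2: nets.} Suppose that $\sigma_j(\ph)\le\vep_j$ and $1+\|\ph\|_j\le H_j$. Then $|\ph|+|\nabla_G\ph|\le3\vep_j$ at some point of a fixed $(\vep_j/H_j)$-net of some face $G$. This net has at most $C(H_j/\vep_j)^{\dim G}$ points. Write $\bar\sigma_j=\min\{\sigma_j(\ph),1\}$. A union bound, in which the indices with $\vep_j=1$ are ignored, gives
\[
\P\big(\bar\sigma_j\le\vep_j,\ 1+\|\ph\|_j\le H_j,\ \forall j\in J\big)\le\prod_{j\in J}CH_j^d\vep_j^{3/4}.
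\]
Summing over dyadic values of all the $\vep_j$ and $H_j$, we get
\[
\E\prod_{j\in J}\bar\sigma_j^{-1/2}(1+\|\ph\|_j)^{-d-1}\le C^{|J|}.
\]
By \eqref{e:norms}, $\E\prod_j(1+\|\ph\|_j)^{d+2}\le\prod_jC(1+\|g\|_j)^{d+2}$. The Cauchy--Schwarz inequality now yields \eqref{e:dec1}.
\end{proof}

Since $b$ does not depend on $K$, we may now fix
\begin{equation}\label{e:par}
\nu:=b/64,\qquad a:=\nu/2,\qquad K\ge2+2d(d+2)/a .
\end{equation}
The count $F_j$ is invariant under scaling of its argument. Lemma \ref{l:count}, Jensen's inequality and \eqref{e:dec1} for a single cell therefore give
\begin{equation}\label{e:second}
\big(\E F_j(g+\sqrt sf)^2\big)^{1/2}\le C\big(1+\|g\|_j/\sqrt s\big)^a .
\end{equation}
Since $F_D\le\sum_jF_j$, it follows that $F_D(f)\in L^2$ and $\E F_D(f)\le Cn$.

\section{The pivotal measure}\label{s:piv}

In this section $\Phi=F_D$, and faces are the open faces of the boxes of $D$. A critical zero $x\in G$ is \emph{Morse} if $\nabla^2_G\ph(x)$ is invertible and $\ph$ has non-zero derivative at $x$ in each coordinate direction of the box that is transversal to $G$. If $x$ is Morse and is the only critical zero of $\ph$, set
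\[
\Delta_D(x,\ph):=F_D(\ph+\delta)-F_D(\ph-\delta),\qquad\delta>0\text{ small}.
\]
By the isotopy lemma, the value is unchanged if $\delta$ is replaced by $\delta w$ for a smooth $w>0$. When a Morse critical value is crossed, the homotopy type of a superlevel set in a box changes by the attachment of at most one cell \cite{GM,Han}. Hence $|\Delta_D|\le2$.

The jump $\Delta_D(x,\ph)$ is also unchanged by small $C^2$ perturbations that keep $x$ a critical zero. Indeed, fix a small $\delta$ and let $\ph'$ be such a perturbation. By the inverse function theorem and compactness, the family $\ph'+y$, $|y|\le\delta$, has no critical zero other than $x$ at $y=0$. Further, $F_D(\ph'\pm\delta)=F_D(\ph\pm\delta)$ by the isotopy lemma.

Fix $s\in(0,1]$ and a smooth $g$, and let $\ph=g+\sqrt sf$. For $x\in G$, let $\varrho_x$ be the density at the origin of $(\ph,\nabla_G\ph)(x)$, and put
\[
\langle H\rangle_x^g:=\varrho_x\,\E\Big[|\det\nabla_G^2\ph(x)|\,H(x,\ph)\,\Big|\,\ph(x)=0,\ \nabla_G\ph(x)=0\Big].
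\]
At a vertex the determinant is one, and integration over $G$ means evaluation.

Under this conditioning the field has the law of $\ph-\Pi_x\ph$. Here $\Pi_x\ph$ is the combination of $r(\cdot-x)$ and its first derivatives along $G$ that has the same value and $G$-gradient at $x$ as $\ph$. Since $p$ is a density, any finite family of distinct derivatives of $f$, at the same or at different points, is non-degenerate. By Bulinskaya's lemma \cite[Chapter 6]{AW}, the point $x$ is then almost surely Morse, and is the only critical zero of the conditioned field.

The next formula is a one-point version of the pivotal formulae of \cite{BMR,BMM2}.

\begin{lemma}\label{l:piv}
The map $g\mapsto\langle\Delta_D\rangle^g_x$ is continuous in $C^2(D)$, and for every smooth $h$,
\[
\partial_hu_s(g)=\sum_G\int_Gh(x)\,\langle\Delta_D\rangle_x^g\,dx .
\]
\end{lemma}
\begin{proof}
Continuity follows by dominated convergence, from the representation $\ph-\Pi_x\ph$ and the local constancy of $\Delta_D$.

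Let $w>0$ be smooth. On $G\times(0,\vep)$ consider the Gaussian map
\[
(x,y)\mapsto\big(\ph+yw,\ \nabla_G(\ph+yw)\big)(x).
\]
Its zeroes are the critical zeroes of the family $\ph+yw$. At such a point the modulus of its Jacobian is $w\,|\det\nabla_G^2(\ph+yw)|$. We use the weighted Rice formula \cite[Theorem 6.4 and Proposition 6.5]{AW}, extended to bounded measurable weights by a monotone class argument. It says that the expected sum of $H(x,\ph+yw)$ over these zeroes equals $\int_0^\vep\int_Gw\,\langle H\rangle_x^{g+yw}\,dx\,dy$.

In particular, almost surely the zeroes are finite in number, Morse, and occur at distinct values of $y$. So $F_D(\ph+\vep w)-F_D(\ph)$ is the sum of the corresponding jumps, and
\[
u_s(g+\vep w)-u_s(g)=\int_0^\vep\sum_G\int_Gw\,\langle\Delta_D\rangle_x^{g+yw}\,dx\,dy .
\]
Write $h=w_1-w_2$ with $w_1,w_2>0$, apply this identity twice, and use continuity.
\end{proof}

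\begin{lemma}\label{l:mass}
For every $j$,
\[
\sum_G\int_{G\cap Q_j}\langle1\rangle^g_x\,dx\le m_j(s,g):=\frac C{\sqrt s}\Big(1+\frac{\|g\|_j}{\sqrt s}\Big)^a\exp\Big(-\frac{c\,\sigma_j(g)^2}s\Big).
\]
Consequently,
\begin{equation}\label{e:grad}
\|Du_s(g)\|^2\le4C_*\sum_jm_j(s,g)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $\gamma=g/\sqrt s$. Under the conditioning, $\nabla^2_Gf(x)$ has bounded covariance, and its mean is linear in $(\gamma,\nabla_G\gamma)(x)$. Expand the determinant and absorb polynomial factors in the Gaussian density. This gives
\[
\langle1\rangle_x^g\le\frac C{\sqrt s}\,e^{-2c(\gamma(x)^2+|\nabla_G\gamma(x)|^2)}\,\mathcal M(\nabla_G^2\gamma(x)),
\]
where $\mathcal M$ is the sum of the moduli of all minors, the empty minor being one.

If $G\cap Q_j$ has positive measure in $G$, its closure is a face of $D_j$. Half of the exponent therefore yields the last factor of $m_j$. It remains to show that
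\begin{equation}\label{e:bez}
\int_{G\cap Q_j}e^{-c|\nabla_G\gamma|^2}\mathcal M(\nabla_G^2\gamma)\,dx\le C(1+\|\gamma\|_j)^a .
\end{equation}

Cut $G\cap Q_j$ into boxes of diameter at most $(1+\|\gamma\|_j)^{-1/(K-2)}$. By \eqref{e:par}, $C(1+\|\gamma\|_j)^a$ boxes suffice. On each box, $\gamma$ is within $O(1)$ in $C^2$ of a polynomial $P$ of degree less than $K$. So the integrand is at most $Ce^{-c|\nabla_GP|^2/2}\mathcal M(\nabla_G^2P)$.

Consider the minor with rows $I$ and columns $I'$, and freeze the variables outside $I'$. The minor is the Jacobian of the map $x_{I'}\mapsto(\partial_iP)_{i\in I}$. By B\'ezout's theorem, every point has at most $K^{|I|}$ regular preimages under this map. The area formula bounds the contribution of the minor by $K^{|I|}\int_{\R^{|I|}}e^{-c|y|^2/2}dy$. This proves \eqref{e:bez}.

Finally, Lemma \ref{l:piv} gives $|\partial_{q*v}u_s(g)|\le2\sum_jm_j\|q*v\|_j$, and \eqref{e:grad} follows from \eqref{e:bessel}.
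\end{proof}

\section{Exponential moments: Proof of Proposition \ref{p:key}}\label{s:mom}

We repeatedly use the following inequality. Let $Y_j\ge0$ be random variables and $E_j$ events, indexed by at most $n$ cells, and let $\beta>0$. Suppose that for every set $I$ of indices,
\[
\E\prod_{j\in I}Y_j^2e^{2\beta Y_j}\le C_1^{2|I|},\qquad\P\Big(\bigcap_{j\in I}E_j\Big)\le\delta^{2|I|}.
\]
Then
\begin{equation}\label{e:sparse}
\E\exp\Big(\beta\sum_jY_j\one_{E_j}\Big)\le\sum_I\E\prod_{j\in I}\beta Y_je^{\beta Y_j}\one_{E_j}\le(1+C_1\beta\delta)^n\le e^{C_1\beta\delta n}.
\end{equation}
Here we used $e^y\le1+ye^y$, and then the Cauchy--Schwarz inequality.

Given $\theta\le\theta_0s^\nu$, let $s_0=\theta^{1/\nu}\le s$. We take $\theta_0$ small, so that in particular $s_0\le\frac12$. We treat the two terms of
\[
\Phi-M_s=(M_{s_0}-M_s)+(\Phi-M_{s_0})
\]
separately, at the parameter $2\theta$. The proposition then follows by the Cauchy--Schwarz inequality.

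\subsection{The martingale part}
For $\tau\in(0,1]$ let
\[
g=B_{1-\tau},\qquad Y_j=1+\|g\|_j,\qquad E_j=\{X_j(g)>\tau^{-1/8}\}.
\]
If $\tau\le\frac12$, then $X_j(\sqrt{1-\tau}f)\le\sqrt2X_j(f)$. So by \eqref{e:dec} the events $E_j$ satisfy the hypothesis of \eqref{e:sparse} with $\delta=C\tau^{4\nu}$. For $\tau>\frac12$ this is trivial. By \eqref{e:norms}, the $Y_j$ satisfy their hypothesis for all $\beta\le1$.

Off $E_j$ we have $\sigma_j(g)\ge\tau^{1/8}$ and $Y_j\le\tau^{-1/8}$, so the exponential factor makes $m_j$ bounded. Therefore
\[
m_j(\tau,g)^2\le C+C\tau^{-1-a}Y_j\one_{E_j}.
\]
From \eqref{e:grad} and \eqref{e:sparse} we obtain
\begin{equation}\label{e:fixed}
\log\E\exp\big(\gamma\|Du_\tau(B_{1-\tau})\|^2\big)\le C\gamma n\tau^{-1+\nu},\qquad0<\gamma\le c\tau^{1+a}.
\end{equation}
In particular $\E\|Du_\tau(B_{1-\tau})\|^2\le Cn\tau^{-1+\nu}$. By \eqref{e:clark}, this gives $\E(\Phi-M_s)^2\le Cns^\nu$.

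Let $\omega$ be the probability density on $[s_0,s]$ that is proportional to $\tau^{a-1}$, so that $\omega(\tau)\ge a\tau^{a-1}$. The value $\gamma=8\theta^2/\omega(\tau)$ is allowed in \eqref{e:fixed}, because $\theta^2s_0^{-2a}=\theta$ is small. H\"older's inequality with weights $\omega$ gives
\[
\log\E\exp\Big(8\theta^2\int_{s_0}^s\|Du_\tau\|^2d\tau\Big)\le\int_{s_0}^s\omega(\tau)\log\E\exp\Big(\frac{8\theta^2}{\omega(\tau)}\|Du_\tau\|^2\Big)d\tau\le C\theta^2ns^\nu .
\]
Any continuous martingale $N$ started at zero satisfies $\E e^{N}\le(\E e^{2\langle N\rangle})^{1/2}$. We conclude that
\begin{equation}\label{e:mart}
\E\,e^{\pm2\theta(M_{s_0}-M_s)}\le e^{C\theta^2ns^\nu}.
\end{equation}

\subsection{Proof of \eqref{e:low}}
Let $g=B_{1-s_0}$ and write $f=g+\sqrt{s_0}f_1$. Let $f_2$ be a further independent copy of the field, and put $f'=g+\sqrt{s_0}f_2$. Then $M_{s_0}=\E_2F_D(f')$, where $\E_2$ integrates over $f_2$ only. With $y=s_0^{-1/8}$, define
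\[
E_j'=\{X_j(g)>y\}\cup\{\|f_1\|_j>y\},\qquad E_j''=E_j'\cup\{\|f_2\|_j>y\}.
\]
These events imply $X_j(g)X_j(f_1)X_j(f_2)>y$. By independence and \eqref{e:dec}, both families satisfy the hypothesis of \eqref{e:sparse} with $\delta=Cs_0^{4\nu}$.

Off $E_j''$, both $\|f-g\|_j$ and $\|f'-g\|_j$ are at most $s_0^{3/8}<s_0^{1/8}\le\sigma_j(g)$. Lemma \ref{l:stab} thus gives
\begin{equation}\label{e:two}
-\sum_j\E_2\big[F_j(f')\one_{E_j''}\big]\le\Phi-M_{s_0}\le\E_2\sum_jF_j(f)\one_{E_j''}.
\end{equation}
On the left we keep the expectation inside the sum, because averaging over $f_2$ removes the heavy tail of $F_j$. With $Y_j=1+\|g\|_j$, the Cauchy--Schwarz inequality and \eqref{e:second} give
\[
\E_2\big[F_j(f')\one_{E_j''}\big]\le Cs_0^{-a/2}\,Y_j\big(\one_{E_j'}+s_0^{4\nu}\big).
\]
The number $\theta s_0^{-a/2}=\theta^{3/4}$ is small. We separate the two sums by Cauchy--Schwarz and apply \eqref{e:sparse} to each, with sure events in the second. Recalling that $\theta=s_0^\nu$, we get
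\[
\log\E\,e^{-2\theta(\Phi-M_{s_0})}\le C\theta ns_0^{4\nu-a/2}\le C\theta^2ns^\nu .
\]
Together with \eqref{e:mart}, this proves \eqref{e:low}.

\subsection{Proof of \eqref{e:up}}
Let $\Omega_\ell=\{\max_j\log X_j(f)\le\ell\}$. By \eqref{e:dec}, $\P(\Omega_\ell^c)\le Cne^{-b\ell}$. Now put $Y_j=F_j(f)\one_{\{\log X_j(f)\le\ell\}}$. Lemma \ref{l:count} gives
\[
Y_j^2\le CX_j(f)^{b/2},\qquad Y_j\le C\ell^{k-1}\big(1+\log X_j(f)\big).
\]
For $\theta\le\theta_0\ell^{1-k}$ it follows that $Y_j^2e^{4\theta Y_j}\le CX_j(f)^b$. By \eqref{e:dec}, we may then use \eqref{e:sparse} with $\beta=2\theta$. The right inequality of \eqref{e:two} and Jensen's inequality yield
\[
\E\big[e^{2\theta(\Phi-M_{s_0})};\Omega_\ell\big]\le\E\exp\Big(2\theta\sum_jY_j\one_{E_j''}\Big)\le e^{C\theta ns_0^{4\nu}}\le e^{C\theta^2ns^\nu}.
\]
Together with \eqref{e:mart}, this proves \eqref{e:up}.\qed

\section{Concentration of the bracket: Proof of Proposition \ref{p:br}}\label{s:br}

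We now use the standard coordinates, and $D$ is a box of full dimension.

\subsection{Uniqueness at a critical zero}
In this subsection $d\ge2$ and Assumption P holds. Take a real, non-zero Schwartz function $k$ with spectrum in a small ball about the origin, and set $h_0=k^2*k^2$. Then $h_0>0$ everywhere, and $\|h_0\|_j$ decays faster than any power of $|j|$. Further, $h_0=q*v_0$, where $\widehat v_0$ is bounded and compactly supported. In particular, $f+yh_0$ and $f$ have equivalent laws for each $y\in\R$.

The first part of the next proof is the argument of \cite{NSch,BK}, adapted to Gaussian fields as in \cite{Sev}. We include it because we need the conditioned statement.

\begin{lemma}\label{l:uniq}
Conditionally on $f(x)=0$ and $\nabla f(x)=0$, almost surely each of the sets $\{f>0\}$ and $\{f<0\}$ has at most one unbounded component.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat positive sets. Let $S_y=\{f+yh_0>0\}$, which increases with $y$.

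For full cells, \eqref{e:dec1} gives $\P(\sigma_j(f)\le\vep)\le C\vep^{1/4}$. By the Borel--Cantelli lemma, almost surely for every $m$ we have $\sigma_j(f)>m\|h_0\|_j$ for all cells outside some cube $U$. By the isotopy lemma, inclusion then induces a bijection between the components of the sets $S_y\setminus\operatorname{int}U$, for $|y|\le m$. This bijection preserves boundedness, and only finitely many of these components meet $\partial U$. It follows that almost surely
\begin{equation}\label{e:mono}
\text{for all }y'<y,\text{ each unbounded component of }S_y\text{ contains an unbounded component of }S_{y'}.
\end{equation}

By ergodicity, the number $N$ of unbounded components of $S_0$ is almost surely constant. By equivalence of laws, it is the same for $S_y$, for each fixed $y$. Suppose that $N\ge2$. For a large ball and a large $y$, with positive probability the ball meets $\min\{N,3\}$ unbounded components of $S_0$ and is contained in $S_y$. If $N<\infty$, then by \eqref{e:mono} the set $S_y$ has fewer than $N$ unbounded components on this event, which is a contradiction.

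If $N=\infty$, then on this event a single component of $S_y$ contains three unbounded components of $S_y\setminus\operatorname{int}U$. By equivalence, $S_0$ has such a component with positive probability. Enlarge the cube until the part of this component inside $U$ is connected within the larger cube. We find a deterministic cube $U'$ with the following property. With positive probability, $S_0\cap U'$ has a component whose removal leaves at least three unbounded pieces of the component of $S_0$ that contains it.

The expected number of such trifurcations among disjoint translates of $U'$ inside $\Lambda_R$ is at least $cR^d$ for large $R$. The Burton--Keane counting lemma \cite{BK} bounds their number by the number of components of $S_0\cap\partial\Lambda_R$. The latter has mean $O(R^{d-1})$ by \eqref{e:second}. This contradiction shows that $N\le1$.

Applying \eqref{e:mono} with integer $y'$, we see that almost surely $S_y$ has at most one unbounded component for \emph{all} real $y$ at once. Apply the Rice formula from Lemma \ref{l:piv}, with $w=h_0$, to the indicator that this fails. For almost every $(x,y)$, uniqueness then holds almost surely for $f+yh_0$ conditioned to have a critical zero at $x$. That field is $f-\Pi_xf+y(h_0-\Pi_xh_0)$, a Cameron--Martin translate of $f-\Pi_xf$. Their laws are equivalent, and stationarity extends the conclusion to every $x$.
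\end{proof}

\subsection{The gradient is almost local}
Fix $s\in(0,1)$ and let $\tau\in[s,1]$. In this subsection and the next, constants may depend on $s$. Write $\cJ g=(g,\nabla g)$. For $\Phi=V_R$, the Kac--Rice formula \cite[Theorem 6.8]{AW} gives
\begin{equation}\label{e:psi}
u_\tau(g)=\int_{\Lambda_R}\psi_\tau(\cJ g(x))\,dx,\qquad\psi_\tau(y_0,y'):=\frac{e^{-y_0^2/(2\tau)}}{\sqrt{2\pi\tau}}\,\E\big|y'+\sqrt\tau\,\nabla f(0)\big| .
\end{equation}
The function $\psi_\tau$ is smooth, and $|\nabla\psi_\tau(y)|\le C(1+|y|)$.

For both functionals we may thus write $\partial_hu_\tau(g)=\sum_j\mu_j(\tau,g)[h]$. Here $\mu_j$ is the part of the integral that lies in the half-open cell $j+[0,1)^d$. Let $|\mu_j|$ be its norm dual to $\|\cdot\|_j$. By \eqref{e:psi}, or by Lemmas \ref{l:piv} and \ref{l:mass}, and then by \eqref{e:bessel},
\begin{equation}\label{e:mu}
|\mu_j(\tau,g)|\le C(1+\|g\|_j),\qquad\|Du_\tau(g')-Du_\tau(g)\|^2\le C_*\sum_j|\mu_j(\tau,g')-\mu_j(\tau,g)|^2 .
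\end{equation}

\begin{lemma}\label{l:local}
For every $\vep>0$ there are an integer $l$, a number $\delta>0$, and functions $\omega_j(\tau,g)$ that do not depend on $R$, with the following two properties. First, $\E\int_s^1\omega_j(\tau,B_{1-\tau})^2\,d\tau\le\vep$. Second,
\[
|\mu_j(\tau,g+h)-\mu_j(\tau,g)|\le\omega_j(\tau,g)
\]
whenever $U:=Q_j+[-l,l]^d\subset\Lambda_R$ and $\|h\|_i\le\delta$ for all cells $Q_i\subset U$.
\end{lemma}
\begin{proof}
For $V_R$ take $l=1$, and use the continuity of $\nabla\psi_\tau$ and dominated convergence.

For $F_R$, let $x\in Q_j$ be a Morse critical zero of $\ph$. The jump in the number of positive domains is $+1$ if $x$ is a local maximum. If the Hessian has exactly one positive eigenvalue, then $\{\ph>0\}$ has two local arms at $x$, and the jump is $-1$ precisely when these lie in different domains. In all other cases the jump is zero. Negative domains are described symmetrically.

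Let $\chi_U(x,\ph)$ be the indicator that two arms of the same sign at $x$ lie in different domains of $U$, both of which meet $\partial U$. If $\chi_U=0$, enlarging $U$ does not change the jump. Hence
\[
|\Delta_{\Lambda_R}-\Delta_U|\le4\chi_U .
\]
The indicator $\chi_U$ records whether there is a jump in the number of positive, or of negative, domains that meet $\partial U$. These numbers are isotopy invariants. So $\chi_U$ is locally constant, by the argument used for $\Delta_D$, and $g\mapsto\langle\chi_U\rangle_x^g$ is continuous in $C^2(U)$.

With the brackets taken at noise variance $\tau$, and $h$ ranging as in the statement, set
\[
\omega_j(\tau,g):=\sup_h\int_{Q_j}\Big(\big|\langle\Delta_U\rangle_x^{g+h}-\langle\Delta_U\rangle_x^g\big|+4\langle\chi_U\rangle_x^{g+h}+4\langle\chi_U\rangle^g_x\Big)dx .
\]
This has the second property. For $\delta\le1$ it is at most $C(1+\|g\|_j)$, by Lemma \ref{l:mass}. As $\delta\to0$ it converges to $8\int_{Q_j}\langle\chi_U\rangle_x^g\,dx$.

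Let $g=B_{1-\tau}$. Adding the independent noise to $g$ gives a field with the law of $f$, so
\[
\E\langle\chi_U\rangle_x^g=C\,\E\big[|\det\nabla^2f(x)|\,\chi_U(x,f)\,\big|\,\cJ f(x)=0\big].
\]
As $l\to\infty$, $\chi_U$ decreases to the indicator that two arms of the same sign lie in different unbounded components. So this expectation tends to zero, by Lemma \ref{l:uniq}. The first property follows by dominated convergence, choosing $l$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of part (a)}
Fix $\vep\in(0,1)$ and take $l,\delta,\omega_j$ from Lemma \ref{l:local}. Let $\mathcal G$ be the set of paths $B$ such that
\[
\sum_j\int_s^1\omega_j(\tau,B_{1-\tau})^2\,d\tau\le C\vep n,\qquad\sum_j\int_s^1(1+\|B_{1-\tau}\|_j)^4\,d\tau\le Cn .
\]
By Markov's inequality, $\P(\mathcal G)\ge3/4$ if $C$ is large enough.

Let $(h_t)$ be a Cameron--Martin shift of the path, of norm at most $\eta\sqrt n$. Then $h_t=q*v_t$ with $\|v_t\|\le\eta\sqrt n$ for all $t$. By \eqref{e:bessel}, at each time the condition in Lemma \ref{l:local} fails for at most $\zeta n$ cells, where $\zeta=C_{l,\delta}(\eta^2+R^{-1})$.

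On these cells we use the first bound of \eqref{e:mu} and the Cauchy--Schwarz inequality. On the remaining cells we use $\omega_j$. For $B\in\mathcal G$ this gives
\[
\Big|\sqrt{\cQ_s(B+h)}-\sqrt{\cQ_s(B)}\Big|^2\le C\big(\vep+\sqrt\zeta+\eta^2\big)n\le C\vep n ,
\]
once $\eta$ is small and $R$ is large. Here $C$ does not depend on $\vep$.

Let $m$ be a median of $\sqrt{\cQ_s}$. Each of the sets $\mathcal G\cap\{\sqrt{\cQ_s}\le m\}$ and $\mathcal G\cap\{\sqrt{\cQ_s}\ge m\}$ has probability at least $1/4$. By the Gaussian isoperimetric inequality \cite{Bor}, for large $R$ their enlargements by the Cameron--Martin ball of radius $\eta\sqrt n$ have probability at least $1-e^{-\eta^2n/4}$. Therefore
\[
\P\big(|\sqrt{\cQ_s}-m|>C\sqrt{\vep n}\big)\le2e^{-\eta^2n/4}.
\]
By \eqref{e:mu}, $\E\cQ_s^2\le Cn^2$. Hence $m^2\le Cn$, and $|\E\cQ_s-m^2|\le C\sqrt\vep\,n$ for large $R$. Since $\vep$ is arbitrary, part (a) follows.

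\subsection{Proof of part (b)}
For the nodal volume, let $g=B_{1/2}$ and $H=\E\nabla^2\psi_{1/2}(\cJ g(0))=\nabla^2\psi_1(0)$. This matrix is block diagonal, with blocks $H_{00}=-\E|\nabla f(0)|/\sqrt{2\pi}\neq0$ and $H'$. By \eqref{e:psi}, the projection of $M_{1/2}$ on the second Wiener chaos is the centered version of $\frac12\int_{\Lambda_R}\cJ g\cdot H\cJ g$. By Plancherel's identity, its variance divided by $n$ converges to a positive multiple of
\[
\int\big(H_{00}+\lm\cdot H'\lm\big)^2p(\lm)^2\,d\lm .
\]
The integral is positive, since a non-zero polynomial vanishes only on a null set. As $\var V_R\ge\var M_{1/2}$, the claim follows.

For nodal domains, the integer translates $v_j$ of $v_0$ satisfy $\sum_j\langle\xi,v_j\rangle^2\le C\|\xi\|^2$ for all $\xi\in L^2$, because $\widehat v_0$ is bounded and compactly supported. Write $u^\Lambda$ for the function $u$ associated with $F_\Lambda$. By \eqref{e:clark} and stationarity,
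\[
\var F_R\ge c\sum_jI(\Lambda_R-j),\qquad I(\Lambda):=\int_0^1\E\big(\partial_{h_0}u^\Lambda_\tau(B_{1-\tau})\big)^2\,d\tau .
\]
It suffices to bound $I(\Lambda)$ below over all cubes $\Lambda$ that contain a sufficiently large ball about the origin.

Suppose instead that $I(\Lambda^{(m)})\to0$ along cubes that exhaust $\R^d$. Passing to a subsequence, for almost every $\tau$ we have $\partial_{h_0}u_\tau^{\Lambda^{(m)}}(B_{1-\tau})\to0$ in probability. By equivalence of laws, the same holds at $B_{1-\tau}+yh_0$ for each $y\in[0,1]$. These variables are dominated by the integrable variable $C_\tau\sum_j(1+\|B_{1-\tau}\|_j)\|h_0\|_j$. Integrating in $y$, we find that
\[
\Gamma_m(y):=F_{\Lambda^{(m)}}(f+yh_0)-F_{\Lambda^{(m)}}(f)\qquad\text{satisfies}\qquad\E[\Gamma_m(y)\mid\cF_{1-\tau}]\to0\ \text{ in }L^1 .
\]

On the other hand, by the Rice formula and Lemma \ref{l:mass}, the family $f+yh_0$, $y\in(0,1)$, has a finite expected number of critical zeroes in all of $\R^d$. The expected number on the boundary faces of $\Lambda^{(m)}$ tends to zero. At each critical zero, the jump $\Delta_{\Lambda^{(m)}}$ is eventually constant in $m$, since two arms that are connected in $\R^d$ are connected in a large cube. So $\Gamma_m(y)$ converges in $L^1$ to $\Gamma(y)$, the sum of these limiting jumps up to $y$.

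It follows that $\E[\Gamma(y)\mid\cF_{1-\tau}]=0$ for almost every $\tau$. Letting $\tau\to0$, we get that almost surely $\Gamma(y)=0$ for all rational $y\in(0,1)$. However, the jumps occur at finitely many distinct values of $y$. By the Rice formula, with positive probability one of them comes from a local maximum, where the jump equals one. This is a contradiction.\qed

\medskip
\noindent
\textbf{Open problem:} For which fields in dimension $d\ge2$ does \textup{(MD$_+$)} hold for $F_R$ in the full range $x_R=o(\sqrt n)$? The truncation $\Omega_\ell$ is used only in the proof of \eqref{e:up}. It can be dropped as soon as $\E\exp\big(c\sum_{j\in J}F_j(f)\big)\le C^{|J|}$ for all finite $J$.

\end{document}
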